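\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem*{introcorollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Os}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cU}{\mathcal{U}}
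\newcommand{\Db}{\mathrm{D}^b}
\newcommand{\diag}{\mathrm{diag}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\pr}{pr}

\title[Fourier--Mukai partners of varieties of Calabi--Yau type]{Fourier--Mukai partners of rationally connected varieties of Calabi--Yau type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Kawamata's finiteness conjecture for a smooth rationally connected variety of Calabi--Yau type. In every dimension, such a variety has only finitely many simply connected Fourier--Mukai partners up to isomorphism in codimension one. The same holds for all partners in dimension at most four, and in higher dimensions under a cohomological condition. Given the existence of good minimal models, these statements hold up to isomorphism. The main step is to show that Calabi--Yau boundaries and their rational periods are derived invariants.
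\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a smooth projective variety over $\C$. A \emph{Fourier--Mukai partner} of $X$ is a smooth projective variety $Y$ with $\Db(Y)\simeq\Db(X)$. Kawamata conjectured that $X$ has only finitely many partners \cite[Conjecture 1.5]{Kaw02}. There are always at most countably many \cite{AT09}. However, Lesieutre \cite{Les15} found a rational threefold with infinitely many, so the problem is to determine for which varieties the conjecture holds.

We say that $X$ is \emph{of Calabi--Yau type} if there is an effective $\Q$-divisor $\Delta$ such that $(X,\Delta)$ is klt and $K_X+\Delta\sim_\Q0$. This class contains the varieties of Fano type and all varieties with semiample anticanonical divisor, such as rational elliptic surfaces. Lesieutre's threefold lies just outside it: it has such a boundary with lc singularities (Example~\ref{ex:lesieutre}). Our first result concerns the rationally connected members of the class. To state it, consider the condition
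\begin{itemize}
\item[(L)] for $2p<\dim X$, every Hodge class in $H^{2p}(X,\Q)$ is a polynomial in divisor classes.
\end{itemize}

\begin{introtheorem}[Finiteness of partners]\label{thm:A}
Let $X$ be a smooth projective rationally connected variety of Calabi--Yau type, of dimension $n$.
\begin{enumerate}
\item Up to isomorphism in codimension one, $X$ has only finitely many simply connected Fourier--Mukai partners.
\item The words ``simply connected'' can be omitted if $n\le4$, and also if $H^*(X,\Z)$ is torsion free and $X$ satisfies \textup{(L)}.
\item If lc pairs of dimension at most $n$ with pseudo-effective log canonical divisor have good minimal models, then \textup{(1)} and \textup{(2)} hold up to isomorphism.
\end{enumerate}
\end{introtheorem}

Parts (1) and (2) are unconditional. The hypothesis of (3) is classical for $n\le 3$. It has been announced in all dimensions in \cite{Ope26}; see the remark after \cite[Assumption 1.1]{Xu26}. With that result, Kawamata's conjecture holds for every $X$ as in (2).

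The conjecture was previously known for surfaces \cite{BM01,Kaw02}, for varieties with $\pm K_X$ ample \cite{BO01}, for abelian varieties \cite{Orl02,Fav12}, and for toric varieties \cite{Kaw13}. If $\pm K_X$ is big, then all partners are K-equivalent to $X$ \cite{Kaw02}, and the question belongs to birational geometry. This fails in the setting of Theorem~\ref{thm:A}. Already rational elliptic surfaces can have arbitrarily many partners \cite{Ueh11}, which are relative moduli spaces of sheaves on the fibers. In higher dimensions the anticanonical fibers can be Calabi--Yau manifolds, whose partners have not been classified.

We therefore do not try to describe the partners. We attach to $(X,\Delta)$ the transcendental lattice $T(X,\Delta)$ of its cyclic cover (Definition~\ref{def:T}), and argue as follows.
\[
\begin{array}{ccccc}
\boxed{\begin{array}{c}\text{Derived}\\ \text{equivalence}\end{array}}
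&\Longrightarrow&
\boxed{\begin{array}{c}\text{Fixed index,}\\ \text{finitely many lattices}\end{array}}
&\overset{\text{boundedness}}{\Longrightarrow}&
\boxed{\begin{array}{c}\text{Finitely many}\\ \text{partners}\end{array}}
\end{array}
\]
The first arrow is the following theorem, in which $X$ need not be rationally connected.

\begin{introtheorem}[Derived invariance]\label{thm:B}
For every $n$ there is an integer $N>0$ with the following property. Let $X$ and $Y$ be Fourier--Mukai partners of dimension $n$, and let $(X,\Delta)$ be a klt Calabi--Yau pair of index $m$. Then there are a klt Calabi--Yau pair $(Y,\Delta')$ of index $m$ and a Hodge isometry
\[
\varphi\colon T(X,\Delta)_\Q\longrightarrow T(Y,\Delta')_\Q
\]
such that $N\varphi$ and $N\varphi^{-1}$ are integral. In particular, being of Calabi--Yau type is a derived invariant.
\end{introtheorem}

For K3 surfaces, the invariance of the transcendental lattice goes back to Mukai \cite{Muk87}. The divisor $\Delta'$ is given by the invariance of the anticanonical ring \cite{Orl03}, and corresponding pluricanonical divisors were compared by Toda \cite{Tod06}. What has to be shown is that $\Delta'$ is again klt, and that its periods are controlled. The boundary may be rigid and arbitrarily reducible, so its cyclic cover is singular. We lift the equivalence to the punctured total spaces of the canonical bundles, in the spirit of the lifting to canonical covers in \cite{BM17}. From the lift we extract an algebraic cycle which carries one volume form to the other.

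The second arrow is a Torelli theorem up to finite ambiguity.

\begin{introtheorem}[Finite Torelli]\label{thm:C}
Fix a bounded set of normal projective varieties, an integer $m>0$, and an integral Hodge structure $T$ with a bilinear form. Up to isomorphism, there are only finitely many klt Calabi--Yau pairs $(X,\Delta)$ of index $m$ such that $X$ lies in the given set and $T(X,\Delta)$ is Hodge isometric to $T$.
\end{introtheorem}

Serebrennikov \cite{Ser26} proved this finiteness for pairs in a fixed crepant birational class. The method for Theorem~\ref{thm:C} is his: a fixed transcendental lattice gives Hodge classes of bounded norm, to which one applies the theorem of Cattani--Deligne--Kaplan \cite{CDK95} and then an isotriviality theorem of Ambro \cite{Amb05}. We need a version in which only the lattice is fixed, and we give a full proof. Together, Theorems~\ref{thm:B} and~\ref{thm:C} reduce Kawamata's conjecture for varieties of Calabi--Yau type to a question of boundedness (Corollary~\ref{cor:bounded}).

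\begin{introcorollary}
A smooth projective variety of Calabi--Yau type has only finitely many Fourier--Mukai partners in any bounded family. In particular, a Calabi--Yau threefold has only finitely many partners which are fibered Calabi--Yau threefolds.
\end{introcorollary}

For Theorem~\ref{thm:A}, boundedness comes from results of Birkar \cite{Bir23} and Xu \cite{Xu26}, once the partners are known to be rationally connected. Two cases remain open. We do not control the partners that are not simply connected when $n\ge5$ and (2) does not apply. Nor do we prove the conjecture for Calabi--Yau manifolds themselves, where boundedness is missing.

\section{Preliminaries}

\subsection{Notation and conventions}
The ground field is $\C$, and varieties are irreducible. A \emph{Calabi--Yau pair} is a projective klt pair $(X,\Delta)$, where $\Delta\ge0$ is a $\Q$-divisor and $K_X+\Delta\sim_\Q0$. Its \emph{index} is the least $m>0$ with $m(K_X+\Delta)\sim0$. Functors between derived categories are derived. The convolution of kernels $A$ on $U\times V$ and $B$ on $V\times U'$ is written $B\circ A$, and a superscript $t$ exchanges the two factors.

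We use the following facts on Fourier--Mukai transforms \cite[Chapters 4--6]{Huy06}. Partners $X,Y$ have the same dimension $n$, and $K_X$ is torsion if and only if $K_Y$ is. An equivalence is given by a kernel $P\in\Db(X\times Y)$. If $p,q$ are the two projections, then the inverse has kernel $Q=(P^\vee\otimes p^*\omega_X[n])^t$. Thus $Q\circ P$ and $P\circ Q$ are the structure sheaves $\Os_\diag$ of the diagonals. Moreover, there is an isomorphism
\begin{equation}\label{eq:theta}
\theta\colon P\otimes p^*\omega_X\longrightarrow P\otimes q^*\omega_Y.
\end{equation}

\subsection{Transcendental lattices}
Let $X$ be a normal projective variety of dimension $n$. An \emph{$m$-form} on $X$ is a non-zero rational section $\tau$ of $\omega_{X_{\rm reg}}^{\otimes m}$. Put $\Delta_\tau=-\frac1m\dv\tau$.

\begin{definition}
An $m$-form $\tau$ is \emph{admissible} if $\Delta_\tau\ge0$ and $\tau$ is not the $k$-th power of an $(m/k)$-form for any divisor $k>1$ of $m$. It is a \emph{volume form} if, in addition, $(X,\Delta_\tau)$ is klt.
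\end{definition}

Calabi--Yau pairs $(X,\Delta)$ of index $m$ correspond to volume $m$-forms up to a scalar.

\begin{construction}\label{con:cover}
For an admissible $m$-form $\tau$ put
\[
F=\{(x,\xi): x\in X_{\rm reg}\smallsetminus\Supp\Delta_\tau,\ \xi\in\omega_{X,x},\ \xi^{\otimes m}=\tau(x)\}.
\]
This is a $\mu_m$-torsor over an open subset of $X$, and it is irreducible by Kummer theory. It carries a nowhere vanishing tautological $n$-form $\Omega$, with $\zeta^*\Omega=\zeta\Omega$ for $\zeta\in\mu_m$. We call $F$ the \emph{root cover} of $\tau$. Let $Z$ be a smooth projective variety birational to $F$.
\end{construction}

\begin{lemma}\label{lem:L2}
An admissible form $\tau$ is a volume form if and only if $\Omega$ is holomorphic on $Z$. In that case, a holomorphic $n$-form $\Theta$ on $Z$ with $\zeta^*\Theta=\zeta\Theta$ for all $\zeta\in\mu_m$ is a constant multiple of $\Omega$.
\end{lemma}

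\begin{proof}
A rational top form on $Z$ is holomorphic if and only if it is square integrable. We have $\int_F|\Omega|^2=m\int_X|\tau|^{2/m}$. Computing on a log resolution, we see that this integral is finite exactly when $(X,\Delta_\tau)$ is klt.

Next, write $\Theta=h\Omega$. Then $h$ is a rational function on $X$, and $\int_X|h|^2|\tau|^{2/m}<\infty$. Since $\tau$ has no zeros, $h$ has no poles. So $h$ is constant.
\end{proof}

\begin{definition}\label{def:T}
Let $(X,\Delta)$ be a Calabi--Yau pair with volume form $\tau$. Its \emph{transcendental lattice} $T(X,\Delta)$ is the smallest saturated Hodge substructure of $H^n(Z,\Z)/\text{torsion}$ whose complexification contains $[\Omega]$. We equip it with the cup product $\langle\ ,\ \rangle$.
\end{definition}

\begin{remark}\label{rem:T}
We record three properties of this lattice.
\begin{enumerate}
\item Pullback by a birational morphism of smooth projective varieties is a split injection on integral cohomology and preserves the cup product. So $T(X,\Delta)$ does not depend on $Z$, and is unchanged by isomorphisms of $X$ in codimension one. By Lemma~\ref{lem:L2}, the property of being a volume form is unchanged as well.
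\item The class $[\Omega]$ is primitive for every ample class on $Z$. Hence so is $T(X,\Delta)$, and the cup product polarizes it up to sign.
\item A morphism of rational Hodge structures defined on $T(X,\Delta)_\Q$ is determined by its value on $[\Omega]$.
\end{enumerate}
\end{remark}

\subsection{Bounded families}
A set of projective varieties is \emph{bounded} if its members occur among the fibers of one projective morphism between schemes of finite type. It is \emph{bounded in codimension one} if each member is isomorphic in codimension one to a member of a bounded set. We may take the latter to be normal. A Calabi--Yau pair of index $m$ is $\frac1m$-lc, so we have the following special cases of known results.

\begin{theorem}\label{thm:RCbounded}
Fix $n$ and $m$. Consider the rationally connected varieties $X$ of dimension $n$ which underlie a Calabi--Yau pair of index dividing $m$.
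\begin{enumerate}
\item \textup{\cite[Theorem 1.6]{Bir23}} They are bounded in codimension one.
\item \textup{\cite[Theorem 1.4]{Xu26}} They are bounded under the hypothesis of Theorem~\textup{\ref{thm:A}(3)}, in particular if $n\le3$.
\end{enumerate}
\end{theorem}

\subsection{Correspondences}\label{sec:corr}
Let $U,V,U'$ be smooth quasi-projective varieties of dimension $d$. Call a closed subset $W\subset U\times V$ \emph{biproper} if it is proper over both factors. If $W'\subset V\times U'$ is also biproper, then classes $\gamma\in\CH_*(W)_\Q$ and $\gamma'\in\CH_*(W')_\Q$ have a composition $\gamma'\circ\gamma$. It is supported on $W'\circ W=\pr_{13}(W\times_VW')$.

By Chatzistamatiou and R\"ulling \cite[Theorem 3.1.8]{CR11}, such classes act on the Hodge cohomology $\bigoplus H^j(\Omega^i)$, compatibly with composition. A class of dimension $d+e$ shifts the bidegree by $(-e,-e)$, so it kills $H^0(U,\Omega^d_U)$ unless $e=0$. We obtain maps
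\[
\gamma_*\colon H^0(U,\omega_U)\to H^0(V,\omega_V),\qquad(\gamma'\circ\gamma)_*=\gamma'_*\gamma_*,
\]
which depend only on the $d$-dimensional components. A prime cycle $C$ of dimension $d$ acts by pullback to $C$ followed by the trace to $V$. It acts by zero if it does not dominate $V$.

A complex $A\in\Db(U\times V)$ supported on $W$ has a localized Chern character $\ch_W(A)$, and hence a Mukai vector
\[
v(A)=\ch_W(A)\cap\big(\sqrt{\td(U\times V)}\cap[U\times V]\big)\in\CH_*(W)_\Q.
\]
We need three properties; see \cite[\S\S18.1--18.3]{Ful98} and \cite[Chapter 11]{Rob98}.
\begin{itemize}
\item[(M1)] $v(B\circ A)=v(B)\circ v(A)$. This follows from the multiplicativity of localized Chern characters and Riemann--Roch with supports.
\item[(M2)] The degree $i$ part of $\ch_W(A^\vee)$ is $(-1)^i$ times that of $\ch_W(A)$.
\item[(M3)] There is an integer $N>0$, depending only on $d$, such that $Nv(A)$ comes from $\CH_*(W)$. Indeed, the graph construction defines $\ch_W(A)\cap\alpha$ as the pushforward of the ordinary Chern character of a virtual vector bundle, evaluated on a cycle which is integral if $\alpha$ is.
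\end{itemize}

\section{Derived invariance of periods}
In this section $X,Y$ are partners of dimension $n$, and $P,Q,\theta$ are as in \eqref{eq:theta}.

\subsection{Lifting the kernel}
Let $X^\times$ be the total space of $\omega_X$ with the zero section removed. It has dimension $d=n+1$, and $\Gm$ acts on it by scaling. Sections of $\omega_X^{-k}$ are the same as functions of weight $k$ on $X^\times$. Let $\vartheta_X$ be the tautological $n$-form on $X^\times$, and put $\eta_X=d\vartheta_X$. In local coordinates,
\[
\vartheta_X=\xi\,dx_1\wedge\dots\wedge dx_n,\qquad\eta_X=d\xi\wedge dx_1\wedge\dots\wedge dx_n.
\]
Thus $\eta_X$ is a nowhere vanishing top form of weight one, and its contraction with the Euler field is $\vartheta_X$. Since $X$ is projective, every regular top form of weight one is a constant multiple of $\eta_X$.

\begin{construction}
Let $I_{XY}$ be the variety of triples $(x,y,u)$, where $u\colon\omega_{X,x}\to\omega_{Y,y}$ is an isomorphism. There are $\Gm$-torsors
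\[
X^\times\times Y^\times\overset{\pi}{\longrightarrow}I_{XY}\overset{\rho}{\longrightarrow}X\times Y,
\]
the first being the quotient by the diagonal action. Put $L=p^*\omega_X^{-1}\otimes q^*\omega_Y$. Then $\rho_*\Os=\bigoplus_{k\in\Z}L^k$, and $u$ is a nowhere vanishing section of $\rho^*L$. View $\theta$ as an isomorphism $P\to P\otimes L$, and define
\[
P^\flat=\Cone\big(\rho^*\theta-u\colon\rho^*P\to\rho^*(P\otimes L)\big),\qquad
Q^\flat=\big((P^\flat)^\vee\otimes\rho^*p^*\omega_X[d]\big)^t.
\]
Here we identify $I_{XY}$ with $I_{YX}$ by $u\mapsto u^{-1}$. Finally, put
\[
\widetilde P=\pi^*P^\flat,\qquad\widetilde Q=\pi^*Q^\flat\cong(\widetilde P^\vee[d])^t,\qquad W=\Supp\widetilde P.
\]
\end{construction}

\begin{lemma}\label{lem:push}
We have $\rho_*P^\flat\cong P$ and $\rho_*Q^\flat\cong Q$. The set $W$ is $\Gm$-invariant and biproper.
\end{lemma}

\begin{proof}
Identify each $P\otimes L^k$ with $P$ by a power of $\theta$. The pushforward of $\rho^*\theta-u$ becomes the shift minus the identity on $\bigoplus_{k\in\Z}P$. Its cone is $P$.

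The dual $(P^\flat)^\vee$ is the cone of $\rho^*\theta^\vee-u$, shifted by $[-1]$. The same computation gives $\rho_*(P^\flat)^\vee\cong P^\vee[-1]$, and hence $\rho_*Q^\flat\cong Q$.

Since $\rho$ is affine, each cohomology sheaf of $P^\flat$ has coherent pushforward. So $\Supp P^\flat$ is finite over $X\times Y$, and in particular projective. Finally,
\[
W=\Supp P^\flat\times_XX^\times=\Supp P^\flat\times_YY^\times,
\]
which proves the last assertion.
\end{proof}

\begin{lemma}\label{lem:graph}
There is $c\in\C^\times$ such that $\widetilde Q\circ\widetilde P$ is the structure sheaf of the graph $G_c\subset X^\times\times X^\times$ of multiplication by $c$. Moreover, $W$ surjects onto both $X^\times$ and $Y^\times$.
\end{lemma}

\begin{proof}
Let $\nu\colon I_{XY}\times_YI_{YX}\to I_{XX}$ be the composition of isomorphisms, and put $R=\nu_*(P^\flat\boxtimes Q^\flat)$. This is a bounded coherent complex, because the support of $P^\flat\boxtimes Q^\flat$ is projective. By Lemma~\ref{lem:push} and the K\"unneth formula,
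\[
\rho_*R\cong Q\circ P\cong\Os_\diag.
\]
As $\rho$ is affine, $R$ is a sheaf. It is determined by the action of $\rho_*\Os$ on $\Os_\diag$, which is a homomorphism of $\Os_{X\times X}$-algebras $\rho_*\Os\to\Os_\diag$. So $R$ is the structure sheaf of a section of $\rho$ over the diagonal. Such a section is an automorphism of $\omega_X$, that is, a constant $c$.

The base change of $\nu$ along $\pi\colon X^\times\times X^\times\to I_{XX}$ is the projection $\pr_{13}$ from $X^\times\times Y^\times\times X^\times$. Flat base change gives $\widetilde Q\circ\widetilde P\cong\pi^*R\cong\Os_{G_c}$.

In particular $G_c\subset W^t\circ W$, so $W$ surjects onto $X^\times$. The same argument for $\widetilde P\circ\widetilde Q$ shows that it surjects onto $Y^\times$.
\end{proof}

The next lemma identifies the known isomorphism of anticanonical rings \cite{Orl03} in terms of $W$.

\begin{lemma}\label{lem:ring}
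There is a graded ring isomorphism
\[
\bigoplus_{k\ge0}H^0(X,\omega_X^{-k})\to\bigoplus_{k\ge0}H^0(Y,\omega_Y^{-k}),\qquad s\mapsto s',
\]
such that $s\circ\pr_1=s'\circ\pr_2$ at every point of $W$.
\end{lemma}

\begin{proof}
Convolution with $P$ gives equivalences from $\Db(X\times X)$ and from $\Db(Y\times Y)$ to $\Db(X\times Y)$. Hence multiplication by sections gives isomorphisms
\[
H^0(X,\omega_X^{-k})\cong\Hom(P,P\otimes p^*\omega_X^{-k}),\qquad
H^0(Y,\omega_Y^{-k})\cong\Hom(P,P\otimes q^*\omega_Y^{-k}).
\]
Iterating $\theta$ identifies the right-hand sides. This defines a linear bijection $s\mapsto s'$.

Let $P'$ be the pullback of $P$ to $X^\times\times Y^\times$, and trivialize both canonical bundles there tautologically. Then $\theta$ becomes an automorphism of $P'$, the section $u$ becomes $1$, and $\widetilde P=\Cone(\theta-1)$. The relation between $s$ and $s'$ reads $s=\theta^ks'$ as endomorphisms of $P'$. So $s-s'=(\theta^k-1)s'$ annihilates the kernel and the cokernel of $\theta-1$ on each cohomology sheaf of $P'$. The union of the supports of these kernels and cokernels is $W$, so $s=s'$ on $W$.

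Since $W$ surjects onto $Y^\times$, this property determines $s'$. Hence the bijection is multiplicative.
\end{proof}

\subsection{The cycle of middle dimension}
Let $N$ be the integer from (M3) for $d=n+1$.

\begin{proposition}\label{prop:cycle}
There is a cycle $\Gamma=\sum_jr_jC_j$, with $r_j\in\frac1N\Z$ and $\Gm$-invariant $d$-dimensional subvarieties $C_j\subset W$, such that
\[
\Gamma_*\eta_X=a\,\eta_Y,\qquad\Gamma^t_*\eta_Y=a'\eta_X
\]
for constants $a,a'$ with $aa'=c^{-1}$.
\end{proposition}

\begin{proof}
Consider the $d$-dimensional component of $v(\widetilde P)$. By (M3), its $N$-th multiple is integral. The flat pullback $\CH_{d-1}(\Supp P^\flat)\to\CH_d(W)$ along a $\Gm$-torsor is surjective. So this component is represented by a cycle $\Gamma$ of the required form.

The canonical bundles of $X^\times$ and $Y^\times$ are trivial, so $\sqrt{\td(X^\times\times Y^\times)}$ has only terms of even degree. The $d$-dimensional component has codimension $d$. By (M2), passing from $\widetilde P$ to $\widetilde P^\vee$ multiplies it by $(-1)^d$. The shift $[d]$ multiplies it by $(-1)^d$ again. Hence the $d$-dimensional component of $v(\widetilde Q)$ is $\Gamma^t$.

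The $d$-dimensional component of $v(\Os_{G_c})$ is $[G_c]$. Now (M1), Lemma~\ref{lem:graph} and Section~\ref{sec:corr} give
\[
\Gamma^t_*\Gamma_*\eta_X=[G_c]_*\eta_X=c^{-1}\eta_X.
\]
Finally, $\Gamma$ is invariant, so $\Gamma_*\eta_X$ and $\Gamma^t_*\eta_Y$ are regular top forms of weight one. They are therefore constant multiples of $\eta_Y$ and $\eta_X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $\tau$ be a volume form of $(X,\Delta)$. Then $s=\tau^{-1}$ is a regular section of $\omega_X^{-m}$. Let $s'$ correspond to $s$ under Lemma~\ref{lem:ring}, and put $\tau'=1/s'$. A rational root of a regular section is regular, and $s\mapsto s'$ is a ring isomorphism. So $\tau'$ is admissible. Put $\Delta'=\Delta_{\tau'}$. The root covers and their forms are
\[
F_X=\{s=1\}\subset X^\times,\quad\Omega_X=\vartheta_X|_{F_X},\qquad
F_Y=\{s'=1\}\subset Y^\times,\quad\Omega_Y=\vartheta_Y|_{F_Y}.
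\]

\textbf{Step 1.} We restrict $\Gamma$ to the root covers. Each $C_j$ is invariant and $s$ has weight $m>0$. So $C_j\cap\{s=1\}$ is either empty or reduced of pure dimension $n$. By Lemma~\ref{lem:ring}, it equals $C_j\cap\{s'=1\}$ and lies in $F_X\times F_Y$. Put
\[
\Gamma_1=\sum_jr_j\,[C_j\cap\{s=1\}].
\]

Choose a dense invariant open subset of $Y^\times$ over which every $C_j$ is finite \'etale, possibly empty. It is the preimage of an open subset of $Y$, so it meets $F_Y$. Over this subset, pullback followed by trace makes sense for forms of any degree. This operation commutes with contraction by the Euler fields and with restriction to $F_Y$. Therefore $\Gamma_*\eta_X=a\eta_Y$ gives first $\Gamma_*\vartheta_X=a\vartheta_Y$, and then the first of the equalities
\begin{equation}\label{eq:forms}
(\Gamma_1)_*\Omega_X=a\,\Omega_Y,\qquad(\Gamma_1^t)_*\Omega_Y=a'\,\Omega_X
\end{equation}
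of rational forms. The second follows in the same way.

\textbf{Step 2.} We show that $(Y,\Delta')$ is klt. Let $Z_X,Z_Y$ be smooth projective compactifications of $F_X,F_Y$. Let $\overline\Gamma_1$ be the closure of $\Gamma_1$ in $Z_X\times Z_Y$. By Lemma~\ref{lem:L2}, $\Omega_X$ is holomorphic on $Z_X$. An $n$-dimensional correspondence between smooth projective $n$-folds takes holomorphic $n$-forms to holomorphic $n$-forms. As $a\ne0$, \eqref{eq:forms} shows that $\Omega_Y$ is holomorphic on $Z_Y$. By Lemma~\ref{lem:L2} again, $\tau'$ is a volume form. So $(Y,\Delta')$ is a Calabi--Yau pair of index $m$.

\textbf{Step 3.} We compare the lattices. Let $\varphi$ and $\psi$ be the morphisms of rational Hodge structures induced by $\overline\Gamma_1$ and $\overline\Gamma_1^t$ in degree $n$. They are adjoint for the cup product, and $N\varphi$ and $N\psi$ are integral. By \eqref{eq:forms} and the minimality in Definition~\ref{def:T}, they restrict to maps between $T(X,\Delta)_\Q$ and $T(Y,\Delta')_\Q$.

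We claim that $c=1$. Since $G_c\subset W^t\circ W$, Lemma~\ref{lem:ring} gives $s(c\xi)=s(\xi)$ on $X^\times$. Thus $c^m=1$. On the other hand,
\[
c^{-1}\langle\overline\Omega_X,\Omega_X\rangle=\langle\overline\Omega_X,\psi\varphi\,\Omega_X\rangle
=\langle\varphi\overline\Omega_X,\varphi\Omega_X\rangle=|a|^2\langle\overline\Omega_Y,\Omega_Y\rangle,
\]
so $c$ is a positive real number. This proves the claim.

Thus $\psi\varphi$ fixes $[\Omega_X]$ and $\varphi\psi$ fixes $[\Omega_Y]$. By Remark~\ref{rem:T}(3), $\varphi$ and $\psi$ are mutually inverse on the transcendental parts. Being adjoint, they are isometries. Both lattices are saturated, so $N\varphi$ and $N\psi$ map each into the other.
\end{proof}

\section{Families with a fixed lattice}

\subsection{Isotriviality}

\begin{definition}\label{def:family}
A \emph{family of volume $m$-forms} over a smooth variety $S$ consists of the following data.
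\begin{enumerate}
\item A flat projective morphism $\cX\to S$ whose fibers $X_t$ are normal varieties of dimension $n$. Let $\cU\subset\cX$ be its smooth locus.
\item A section $\sigma$ of $\omega_{\cU/S}^{-m}$ such that $\sigma_t^{-1}$ is a volume form on $X_t$ for every $t\in S$. Let $\cF\to S$ be the family of root covers, and let $\Omega_t$ be the tautological form on $F_t$.
\item A smooth projective morphism $\cZ\to S$ containing $\cF$ as an open subset which is dense in every fiber $Z_t$.
\end{enumerate}
We write $\Delta_t=\frac1m\dv\sigma_t$.
\end{definition}

These data can be pulled back to any smooth variety over $S$. The next proposition is a form of Ambro's isotriviality theorem \cite{Amb05}. In the present situation it has a short direct proof.

\begin{proposition}\label{prop:isotrivial}
Suppose that $[\Omega_{t_0}]\in H^n(Z_{t_0},\C)$ is invariant under $\pi_1(S,t_0)$ for some $t_0\in S$. Then all the pairs $(X_t,\Delta_t)$ are isomorphic.
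\end{proposition}

\begin{proof}
Every point of $S$ lies on an irreducible curve through $t_0$. Pulling back to its normalization, we may assume that $S$ is a curve. The total space $\cX$ is normal.

\textbf{Step 1.} We extend $\Omega_{t_0}$ to the total space. Let $\overline\cZ$ be a smooth projective compactification of $\cZ$. By the global invariant cycle theorem \cite[Th\'eor\`eme 4.1.1]{Del71}, the morphism of Hodge structures $H^n(\overline\cZ)\to H^n(Z_{t_0})$ has the invariant part as its image. So $\Omega_{t_0}$ is the restriction of a holomorphic $n$-form $\Theta$ on $\overline\cZ$.

The group $\mu_m$ acts birationally on $\overline\cZ$, and hence on its holomorphic forms. After averaging, we have $\zeta^*\Theta=\zeta\Theta$ for all $\zeta\in\mu_m$. The classes $[\Theta|_{Z_t}]$ form a non-zero flat section. By Lemma~\ref{lem:L2}, it follows that $\Theta|_{Z_t}=h(t)\Omega_t$ with $h$ nowhere zero.

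\textbf{Step 2.} We construct a vector field. Let $z$ be an \'etale coordinate on a Zariski open subset of $S$, and work over that subset. The top form $dz\wedge\Theta$ vanishes nowhere on $\cF$. Define a vector field $v$ on $\cF$ by
\[
\iota_v(dz\wedge\Theta)=\Theta.
\]
Wedging with $dz$ gives $dz(v)=1$. The field $v$ is $\mu_m$-invariant, so it descends to $\cU\smallsetminus\{\sigma=0\}$.

We claim that $v$ is regular along every component $D$ of $\{\sigma=0\}$, and tangent to it. No component is contained in a fiber. So near a general point of $D$ there are analytic coordinates $z,x,y_2,\dots,y_n$ with $D=\{x=0\}$. Let $l/e$ be the coefficient of $D$ in $\frac1m\dv\sigma$, in lowest terms. Since the fibers are klt, $0<l<e$. The normalization of $\cU$ in $\cF$ is locally given by $x=w^e$. It is smooth there, so $\Theta$ is holomorphic on it.

We have $dz\wedge\Theta=w^{-l}\beta$, where $\beta$ is a local generator of $\omega_\cU$. Hence $\Theta=w^{-l}\alpha$ for the meromorphic form $\alpha=\iota_v\beta$ on $\cU$. Write $\alpha=\alpha_1+dx\wedge\alpha_2$, where $\alpha_1$ and $\alpha_2$ do not involve $dx$. Then
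\[
\Theta=w^{-l}\alpha_1+e\,w^{e-1-l}\,dw\wedge\alpha_2.
\]
Holomorphy gives $e\ord_x\alpha_1\ge l>0$ and $e\ord_x\alpha_2\ge l+1-e>-e$. Thus $\ord_x\alpha_1\ge1$ and $\ord_x\alpha_2\ge0$. This proves the claim.

\textbf{Step 3.} We integrate $v$. It is regular in codimension one on a normal variety, so it is a derivation of $\Os_\cX$. It therefore has a local holomorphic flow \cite{Kau65}. The flow covers the translations in $z$ and preserves the divisor of $\sigma$. Since $\cX\to S$ is proper, it identifies nearby fibers together with their boundaries. These isomorphisms are algebraic by GAGA, and $S$ is connected.
\end{proof}

\subsection{The finite Torelli theorem}
We use the following result.

\begin{theorem}[{\cite[Theorem 1.1]{CDK95}}]\label{thm:CDK}
Let $\mathbb V$ be a polarized variation of integral Hodge structures of weight zero on a smooth variety $S$, and fix $K>0$. The pairs $(t,u)$, where $u\in\mathbb V_t$ is an integral Hodge class of self-intersection at most $K$, form an algebraic variety which is finite over $S$.
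\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
We may assume that $T$ is polarized by its form, up to sign, since otherwise there are no such pairs.

\textbf{Step 1.} We parametrize the forms. After a stratification, the given varieties are fibers of finitely many flat projective morphisms $f\colon\cX\to S$ with smooth irreducible bases and normal integral fibers. We treat one of them, with fibers of dimension $n$. Put
\[
\mathcal M=\mathcal Hom\big((\textstyle\bigwedge^n\Omega_{\cX/S})^{\otimes m},\Os_\cX\big).
\]
By generic flatness, over a dense open subset of $S$ this sheaf restricts to $\Os_{X_t}(-mK_{X_t})$ on each fiber. Over a smaller one, $f_*\mathcal M$ is locally free and commutes with base change. We stratify again and replace $S$ by the total space of $f_*\mathcal M$.

Now there is a section $\sigma$ of $\omega_{\cU/S}^{-m}$ such that every pair under consideration is of the form $(X_t,\frac1m\dv\sigma_t)$. Let $\Sigma\subset S$ be the set of points at which $\sigma_t^{-1}$ is a volume form with transcendental lattice Hodge isometric to $T$. By Noetherian induction, it suffices to prove the following: if $S$ is irreducible and $\Sigma$ is dense, then the pairs over some dense open subset of $S$ are all isomorphic.

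\textbf{Step 2.} We shrink $S$ so that Definition~\ref{def:family} applies. We may assume that $S$ is smooth and that no $\sigma_t$ is zero. The fibers of $\cF\to S$ over $\Sigma$ are irreducible, so after shrinking all fibers are. Resolve a relative projective compactification of $\cF$. After shrinking, we obtain $\cZ\to S$ as in Definition~\ref{def:family}(3).

The forms $\Omega_t$ define a rational section of $\omega_{\cZ/S}$. A polar divisor dominating $S$ would give a pole of $\Omega_t$ for general $t$, which is impossible for $t\in\Sigma$. So after shrinking again every $\Omega_t$ is holomorphic. By Lemma~\ref{lem:L2}, we have a family of volume forms.

\textbf{Step 3.} We find a period with finite monodromy. Fix a relatively ample class on $\cZ$. Let $\mathbb H$ be the variation formed by the primitive parts of $H^n(Z_t,\Z)/\text{torsion}$. The variation $\mathbb V=\Hom(T,\mathbb H)$ has weight zero. It is polarized by a positive multiple of $\tr(\phi^\dagger\phi')$, where $\dagger$ denotes the adjoint.

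For $t\in\Sigma$, Remark~\ref{rem:T}(2) gives an isometric embedding of Hodge structures $\phi_t\colon T\to\mathbb H_t$ with image $T(X_t,\Delta_t)$. This is an integral Hodge class in $\mathbb V_t$, and $\tr(\phi_t^\dagger\phi_t)=\operatorname{rk}T$ does not depend on $t$. So all the points $(t,\phi_t)$ lie on one variety $\mathcal H$ as in Theorem~\ref{thm:CDK}.

Since $\Sigma$ is dense, some point $(t_0,\phi_{t_0})$ lies on an irreducible component $S'$ of $\mathcal H$ which dominates $S$. This component is a closed analytic subset of full dimension in the \'etal\'e space of the local system $\mathbb V$. Hence it is a connected component of that space. Thus $S'\to S$ is a finite \'etale cover, and $\phi_{t_0}$ extends to a flat section over $S'$.

The class $[\Omega_{t_0}]$ lies in $\phi_{t_0}(T_\C)$, so it is invariant under the fundamental group of $S'$. Proposition~\ref{prop:isotrivial}, applied over $S'$, completes the proof.
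\end{proof}

\section{Applications}

\subsection{Partners in bounded families}

\begin{corollary}\label{cor:bounded}
Let $X$ be a smooth projective variety of Calabi--Yau type, and let $\mathfrak C$ be a set of Fourier--Mukai partners of $X$.
\begin{enumerate}
\item If $\mathfrak C$ is bounded, then it is finite up to isomorphism.
\item If $\mathfrak C$ is bounded in codimension one, then it is finite up to isomorphism in codimension one.
\end{enumerate}
\end{corollary}

\begin{proof}
Fix a Calabi--Yau pair $(X,\Delta)$, with index $m$ and lattice $T$. By Theorem~\ref{thm:B}, each $Y\in\mathfrak C$ underlies a Calabi--Yau pair of index $m$ whose lattice is Hodge isometric to a lattice between $NT$ and $\frac1NT$. There are finitely many such lattices, so Theorem~\ref{thm:C} gives (1).

For (2), replace each $Y$ by a normal variety in a bounded set to which it is isomorphic in codimension one. By Remark~\ref{rem:T}(1), this variety has a volume $m$-form with the same lattice. Apply Theorem~\ref{thm:C} again.
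\end{proof}

Calabi--Yau threefolds with a fibration over a curve or a surface are bounded \cite{EFG25}. So the corollary in the introduction follows.

\subsection{Rational connectedness of partners}
In this subsection $X$ is a smooth projective rationally connected variety of Calabi--Yau type, of dimension $n>0$, and $\Phi\colon\Db(X)\to\Db(Y)$ is an equivalence. Since $H^j(X,\Os_X)=0$ for $j>0$, every line bundle on $X$ is an exceptional object.

\begin{lemma}\label{lem:split}
There is a finite Galois \'etale cover $Y_1\times Y_2\to Y$, where $Y_1$ is rationally connected and $\omega_{Y_2}$ is trivial. If $\dim Y_2=0$, then $Y$ is rationally connected.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:B}, $Y$ underlies a Calabi--Yau pair. By \cite[Theorem 1.3]{MW21}, such a variety has a finite quasi-\'etale cover which is the product of a rationally connected variety and a variety with trivial canonical class. This cover is \'etale, because $Y$ is smooth. Its Galois closure is again such a product, because $Y_1$ is simply connected. The last assertion is clear.
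\end{proof}

Put $r=\dim Y_2$, and let $G$ be the Galois group.

\begin{proposition}\label{prop:sc}
If $Y$ is simply connected, then it is rationally connected.
\end{proposition}

\begin{proof}
We have $Y=Y_1\times Y_2$. Suppose that $r>0$, and put $E=\Phi(\Os_X)$. We use the Atiyah class $\operatorname{at}(E)$, as in \cite{BF03}. It is central in the graded algebra $\bigoplus\Ext^j(E,E\otimes\Omega_Y^i)$. Up to a non-zero constant, $\ch_k(E)$ is the trace of its $k$-th power.

The splitting of $\Omega_Y$ gives $\operatorname{at}(E)=A_1+A_2$, and $A_1$ commutes with $A_2$. Take $\gamma_1\in H^*(Y_1,\C)$ and $\gamma_2\in H^j(Y_2,\Omega^i_{Y_2})$. Only the terms $A_1^kA_2^{r-i}$ contribute to $\int_Y\ch(E)\,\gamma_1\gamma_2$. But $\omega_{Y_2}$ is trivial, so
\[
A_2^{r-i}\gamma_2\in\Ext^{r-i+j}(E,E\otimes\pr_2^*\omega_{Y_2})\cong\Ext^{r-i+j}(E,E).
\]
This group is zero unless $(i,j)=(r,0)$. So the integral vanishes whenever $(i,j)\ne(r,0)$.

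The class $\ch(E)$ is real and $(0,r)\ne(r,0)$. By complex conjugation, the integral also vanishes for $(i,j)=(r,0)$. Thus $\ch(E)=0$, which contradicts $\chi(E,E)=1$.
\end{proof}

The rank argument in the next lemma is related to Abuaf's work on homological units \cite{Abu17}.

\begin{lemma}\label{lem:HO}
If $X$ satisfies \textup{(L)}, then $H^j(Y,\Os_Y)=0$ for all $j>0$.
\end{lemma}

\begin{proof}
Suppose that $H^j(Y,\Os_Y)\ne0$ for some $j>0$. If $E$ has non-zero rank, then the trace makes this group a direct summand of $\Ext^j(E,E)$. So $\Phi(M)$ has rank zero for every line bundle $M$ on $X$.

Take a point $y\in Y$, and put $E_y=\Phi^{-1}(\Os_y)$ and $\gamma=\ch(E_y)\td(X)$. Then $\chi(M,E_y)=0$ for all $M$. By Riemann--Roch, $\gamma$ is orthogonal to every product of divisor classes.

The cup product is perfect on Hodge classes of complementary degrees. So (L) implies that $\gamma$ has no component of degree greater than $n$. Together with the hard Lefschetz theorem, it implies that $\gamma$ has no component of degree less than $n$. It also implies that $\gamma H=0$ for an ample class $H$. Thus $\gamma$ is a primitive Hodge class of degree $n$, and
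\[
\pm\int_X\gamma^2=\chi(E_y,E_y)=\chi(\Os_y,\Os_y)=0.
\]
By the Hodge--Riemann relations, $\gamma=0$. This contradicts $\chi(\Phi^{-1}(\Os_Y),E_y)=1$.
\end{proof}

\begin{proposition}\label{prop:tf}
If $H^*(X,\Z)$ is torsion free and $X$ satisfies \textup{(L)}, then $Y$ is rationally connected.
\end{proposition}

\begin{proof}
Suppose that $r>0$. The space of holomorphic $r$-forms on $Y_1\times Y_2$ is one-dimensional, and $G$ acts on it by a character. This character is non-trivial, because $h^{r,0}(Y)=0$ by Lemma~\ref{lem:HO}. It defines a non-trivial torsion line bundle $M$ on $Y$.

As $H^1(Y,\Os_Y)=0$, the class $c_1(M)\in H^2(Y,\Z)$ is non-zero. Hence $[M]-[\Os_Y]$ is a non-zero torsion element of $K^0_{\rm top}(Y)$. The equivalence induces an isomorphism $K^0_{\rm top}(X)\cong K^0_{\rm top}(Y)$ \cite[\S2.1]{AT14}. But $K^0_{\rm top}(X)$ is torsion free, by the Atiyah--Hirzebruch spectral sequence. This is a contradiction.
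\end{proof}

\begin{proposition}\label{prop:four}
If $n\le4$, then the partners of $X$ which are not rationally connected form a bounded set.
\end{proposition}

\begin{proof}
Condition (L) holds by the Lefschetz theorem on $(1,1)$-classes. Let $Y$ be such a partner. By Lemma~\ref{lem:HO}, $\chi(\Os_Y)=1$, so $\chi(\Os_{Y_2})=|G|>0$. Hence $r$ is even. We have $r<n$, because $K_X$ is not torsion. So $r=2$, the surface $Y_2$ is a K3 surface, and $G$ is generated by an involution $\iota$.

The involution preserves the maximal rationally connected fibration, so it induces an automorphism $\iota_2$ of $Y_2$. The group $\operatorname{Aut}^0(Y_1)$ is affine, so every morphism $Y_2\to\operatorname{Aut}(Y_1)$ is constant. Hence $\iota=\iota_1\times\iota_2$. By the holomorphic Lefschetz formula, $\iota_1$ has a fixed point. Therefore $\iota_2$ acts freely, and $Y_2/\iota_2$ is an Enriques surface. Enriques surfaces are bounded by \cite{MST20}, as each carries a nef line bundle of self-intersection $2$.

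Let $m$ be the index of a fixed Calabi--Yau pair on $X$. By Theorem~\ref{thm:B}, $Y$ has a volume $m$-form. Its boundary pulls back to $\Delta_1\times Y_2$, where $(Y_1,\Delta_1)$ is an $\iota_1$-invariant Calabi--Yau pair of index dividing $m$. The crepant quotient of this pair by $\iota_1$ is a rationally connected Calabi--Yau pair of dimension at most two, with index dividing $2m$. So the varieties $Y_1/\iota_1$ are bounded, by Theorem~\ref{thm:RCbounded}(2).

The morphism $Y\to Y_1/\iota_1\times Y_2/\iota_2$ is finite of degree at most two. Thus $Y$ has an ample and globally generated divisor $H$ with $H^n$ bounded. The divisor $K_Y+(n+2)H$ is very ample \cite[Example 1.8.23]{Laz04}. Since $-K_Y$ is $\Q$-effective, its degree is at most $(n+2)^nH^n$. Hence the varieties $Y$ are bounded.
\end{proof}

\subsection{Finiteness of partners}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
We may assume that $n>0$. Fix a Calabi--Yau pair $(X,\Delta)$, of index $m$. Let $\mathfrak C$ be the set of rationally connected partners of $X$. By Theorem~\ref{thm:B}, each of them underlies a Calabi--Yau pair of index $m$. By Theorem~\ref{thm:RCbounded}, $\mathfrak C$ is bounded in codimension one, and it is bounded under the hypothesis of (3). By Corollary~\ref{cor:bounded}, $\mathfrak C$ is finite up to isomorphism in codimension one, and up to isomorphism under that hypothesis.

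By Proposition~\ref{prop:sc}, $\mathfrak C$ contains all simply connected partners. If $H^*(X,\Z)$ is torsion free and (L) holds, then it contains all partners, by Proposition~\ref{prop:tf}. If $n\le4$, then the partners outside $\mathfrak C$ are finite up to isomorphism, by Proposition~\ref{prop:four} and Corollary~\ref{cor:bounded}(1). This proves all three statements.
\end{proof}

\subsection{Examples and counterexamples}
We first give examples in every dimension to which Theorem~\ref{thm:A}(2) applies and for which $-K_X$ is not big.

\begin{example}
Let $V$ be a smooth toric Fano variety or a full flag variety, with $\dim V\ge2$. For $k\ge1$, let $X\subset V\times\PP^k$ be a general divisor in the linear system $|\omega_V^{-1}\boxtimes\Os(1)|$. Then $X$ is birationally a projective bundle over $V$, so it is rational. The divisor $-K_X$ is the pullback of $\Os(k)$. It is semiample and not big, and the general fibers of $X\to\PP^k$ are anticanonical hypersurfaces of $V$. By the Lefschetz hyperplane theorem and Poincar\'e duality, $H^*(X,\Z)$ is torsion free and (L) holds. So all partners of $X$ are rationally connected, and they are finite in the sense of Theorem~\ref{thm:A}.
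\end{example}

The klt assumption cannot be relaxed.

\begin{example}\label{ex:lesieutre}
Let $X$ be the blow-up of $\PP^3$ at eight very general points. Lesieutre \cite{Les15} showed that $X$ has infinitely many pairwise non-isomorphic partners, each of which is a blow-up of $\PP^3$ at eight points. Let $\Delta$ be the strict transform of the sum of two general quadrics through the points. Then $\Delta$ is reduced with simple normal crossings, and $K_X+\Delta\sim0$. Moreover, $-K_X$ is nef. Hence the finiteness up to isomorphism in Theorem~\ref{thm:A} and Corollary~\ref{cor:bounded} fails if ``klt'' is replaced by ``lc''. It also fails if ``of Calabi--Yau type'' is replaced by ``with nef anticanonical divisor''.
\end{example}

\begin{remark}
The number of partners in Theorem~\ref{thm:A} is not bounded in terms of $n$ alone. Indeed, it is unbounded on rational elliptic surfaces with a multiple fiber \cite{Ueh11}. In these examples the index of a Calabi--Yau boundary grows with the multiplicity of that fiber.
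\end{remark}

\end{document}
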